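\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\diag}{diag}
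\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{The Cohen--Lenstra--Martinet existence problem for CM fields: the cyclic case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a totally real field and $p$ an odd prime. We show that every cyclic $p$-group is the minus part of the $p$-class group of infinitely many CM quadratic extensions of $F$, with no hypothesis relating $p$ to $F$. An appendix deduces that every odd prime power is the degree of the coefficient field of a newform.
\end{abstract}

\tableofcontents

\section{Introduction}

The heuristics of Cohen, Lenstra and Martinet (\cite{CL84}, \cite{CM90}) describe how class groups vary in a family of number fields. Fix a totally real field $F$ and an odd prime $p$. If $K/F$ is a CM quadratic extension, complex conjugation splits the $p$-part $A_K$ of the class group of $K$ as
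\begin{equation}
A_K=A_F\oplus A_K^-.
\end{equation}
The heuristics predict that $A_K^-$ is isomorphic to a given finite abelian $p$-group $A$ with a frequency proportional to $1/\#\operatorname{Aut}(A)$. Even the following weak consequence is open.

\begin{conjecture}[Existence problem]\label{conj}
For every totally real field $F$, every odd prime $p$ and every finite abelian $p$-group $A$, there are infinitely many CM quadratic extensions $K/F$ with $A_K^-\cong A$.
\end{conjecture}

To prove a case of the conjecture, one must construct ideal classes and then show, for the same field, that there are no others. The known constructions give thin families of fields. The known upper bounds come from congruences or averages and do not say in which family the good fields lie.

Theorem \ref{main} below proves Conjecture \ref{conj} for all $F$, all $p$ and all \emph{cyclic} $A$. The prime $p$ may ramify in $F$, and it may divide the class number of $F$ or the numerator of $\zeta_F(-1)$. One may also require the primes in any given finite set to split in $K$.

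The construction of classes of a given order from elements whose norm is a perfect power goes back to Nagell \cite{Nag22} and Ankeny--Chowla \cite{AC55}. It gives no upper bound. Work on upper bounds has concentrated on $A=0$. For $F=\QQ$ this case is due to Hartung \cite{Ha74}, with refinements by Horie \cite{Ho87}, Kohnen--Ono \cite{KO99} and Wiles \cite{W15}. For general $F$, Naito \cite{Nai91} treated the primes $p$ not dividing a certain multiple of $\zeta_F(-1)$, and Takai \cite{Tak18} gave a quantitative result for large $p$. For $p=3$ the case $A=0$ also follows from the counting of cubic extensions (\cite{DH71}, \cite{DW88}). We know of no published proof of Conjecture \ref{conj} for a non-trivial group $A$ and general $p$.

Like Horie, Naito and Wiles, we use a trace formula. We consider Hecke operators on a definite quaternion algebra whose geometric side involves only fields with a class of order $p^e$, and we show that one such operator has a trace as little divisible by $p$ as this permits. The spectral side is made computable by isolating a single Hilbert modular form. For this we start from a representation induced from a CM field, whose adjoint is the sum of a quadratic character and another induced representation. We annihilate its Selmer group by the method of Ramakrishna \cite{Ra02}, in the form given by Taylor \cite{Ta03}. The use of this method to isolate a modular form is due to Khare \cite{Kh03}, and Thorne \cite{Th16} used primes of norm $-1$ modulo $p$ for dihedral residual representations. Adding one Taylor--Wiles prime \cite{TW95} then turns the trace into a coefficient of a Chebyshev polynomial evaluated in a group ring.

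The appendix contains an application, Theorem \ref{app}, to the degrees of coefficient fields of newforms.

Two questions remain out of reach. A term of the trace formula supplies one element of $K$, hence one ideal class, so we obtain nothing for non-cyclic $A$. Also, the field $K$ is found by looking at the $p$-adic size of a sum, so we cannot prescribe the class group at two primes at once.

\subsection{Notation and conventions}
The field $F$ has degree $d$. We fix $e\geq0$ and put $n=p^e$. We write $G_L$ for the absolute Galois group of a field $L$, and $G_v$, $I_v$, $\Frob_v$ for a decomposition group, its inertia group and an arithmetic Frobenius at $v$. A finite order character $\psi$ of $G_F$ is identified with the Hecke character sending a uniformizer at an unramified $v$ to $\psi(\Frob_v)$. The $p$-adic cyclotomic character is $\eps$, and $\omega$ is the Teichm\"uller lift of its reduction $\ol\eps$.

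We fix an isomorphism $\CC\cong\ol\QQ_p$. Coefficients lie in a finite extension $E/\QQ_p$ containing $\mu_{8p}$, with ring of integers $\OO$ and residue field $k$. We enlarge $E$ when necessary. A congruence with no modulus is taken modulo the maximal ideal, and $\ord_p(p)=1$.

\subsection{Ideal classes of order $n$}
Our lower bound is the following form of Nagell's construction.

\begin{lemma}\label{nagell}
Let $K/F$ be a CM quadratic extension with $\zeta_p\notin K$. Suppose that $u\in K^\times$ is not a $p$th power, that $u\ol u=1$, and that all valuations of $u$ are divisible by $n$. Then $A_K^-$ has an element of order $n$.
\end{lemma}
\begin{proof}
We may assume $e\geq1$. Write $(u)=\mf a^n$. Then $\mf a\ol{\mf a}=(1)$, so the class of $\mf a$ lies in $A_K^-$. If $\mf a^{n/p}=(b)$, then $u=tb^p$ for a unit $t$, and $u^2=u/\ol u=(t/\ol t)(b/\ol b)^p$. Here $t/\ol t$ is a root of unity of order prime to $p$. So $u^2$ is a $p$th power, and hence so is $u$, a contradiction.
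\end{proof}

\subsection{Hilbert modular forms and Galois representations}\label{facts}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over $F$ of parallel weight $2$, with central character $\psi$ of finite order. It has a $p$-adic Galois representation $\rho_\pi$ of determinant $\psi\eps$. At a good prime $\mf l$, the trace and determinant of $\rho_\pi(\Frob_{\mf l})$ are the eigenvalues of $T_{\mf l}$ and $N\mf l\cdot S_{\mf l}$.

Suppose that $\ol\rho_\pi$ is absolutely irreducible. Then $\rho_\pi$ is compatible with the local Langlands correspondence at all finite places (\cite{Ca86}, \cite{Ta89}, and \cite{Ki08} above $p$). We record three consequences. In the first two, $\psi$ has conductor $v^c$ at $v$ with $c\geq1$, and $\mc U_1(v^c)\subset\GL_2(\OO_{F,v})$ is the group of matrices with bottom row $(0,1)$ modulo $v^c$. The representation $\pi_v$ has a non-zero $\mc U_1(v^c)$-fixed vector exactly when it is a principal series with one unramified character, and the vector is then unique up to a scalar.
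\begin{itemize}
\item[(L1)] If $v\nmid p$, the fixed vector exists if and only if $\rho_\pi|_{I_v}\cong1\oplus\psi$. Its $U_v$-eigenvalue is the eigenvalue of $\Frob_v$ on the inertia invariants.
\item[(L2)] If $v\mid p$, the fixed vector exists and has unit $U_v$-eigenvalue if and only if $\rho_\pi|_{G_v}$ has an unramified quotient of rank one. The $U_v$-eigenvalue is then that of $\Frob_v$ on this quotient. (This also uses \cite[Theorem 2.1.4]{W88}.)
\item[(L3)] If $v\nmid p$ and $\lambda$ is unramified, then $\pi_v$ is the twist of the Steinberg representation by $\lambda$ if and only if $\rho_\pi|_{G_v}$ is an extension of $\lambda$ by $\lambda\eps$.
\end{itemize}
We also use the following special case of \cite[Theorem 3.5.5]{Ki09}.

\begin{theorem}[Kisin]\label{kisin}
Let $r:G_F\to\GL_2(\OO)$ be continuous and finitely ramified, with $\eps^{-1}\det r$ of finite order. Suppose that $\ol r$ has solvable image and is absolutely irreducible on $G_{F(\zeta_p)}$, and that $\ol r\cong\ol\rho_{\pi'}$ for some $\pi'$ of parallel weight $2$. Suppose that $r$ and $\rho_{\pi'}$ are both potentially Barsotti--Tate and potentially ordinary at every $v\mid p$. Then $r\cong\rho_\pi$ for some $\pi$ of parallel weight $2$.
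\end{theorem}

\section{Deformations of a dihedral representation}\label{sec:def}

Fix a finite set $S$ of primes of $F$. We may enlarge it so that it contains all primes above $p$ and at least one other prime. By weak approximation, there is a CM quadratic extension $M/F$ in which the primes above $p$ split and the other primes of $S$ ramify. Let $\theta$ be its quadratic character. Choose a prime $v_0\nmid2p$ of $F$ that splits completely in $M(\sqrt{-1})$, and write $v_0=w_0\ol w_0$ in $M$. Similarly write $v=w\ol w$ for each $v\mid p$.

\begin{lemma}
There is a character $\xi:G_M\to\mu_4$ with the following properties.
\begin{enumerate}
\item[(a)] For $v\mid p$, the local character $\xi_{\ol w}$ is trivial, $\xi_w$ has order $2$, and $\xi_w\omega^{-1}$ is ramified.
\item[(b)] It has order $4$ on $I_{w_0}$ and is unramified at $\ol w_0$.
\item[(c)] Any other prime at which $\xi$ ramifies is split over $F$, and $\xi$ is unramified at its conjugate.
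\end{enumerate}
\end{lemma}
\begin{proof}
Local characters as in (a) and (b) exist. For (a), take $\xi_w$ ramified if $\omega$ is unramified at $v$, and unramified otherwise.

Let $S_0$ be the set of primes of $M$ above $pv_0$. Let $V\subset M^\times/M^{\times4}$ be the finite group of classes whose valuations outside $S_0$ are divisible by $4$. The Grunwald--Wang theorem has no special case for the exponent $4$ (\cite[\S9.1]{NSW}), so a non-trivial element of $V$ is locally non-trivial at a set of primes of positive density. Hence there is a finite set $T$, disjoint from $S_0$, such that $V$ injects into $\prod_{w\in T}M_w^\times/M_w^{\times4}$. We may take the primes of $T$ to be unramified and of degree one over $\QQ$, with distinct residue characteristics. By Poitou--Tate duality, any family of $\mu_4$-valued local characters at $S_0$ comes from a global character unramified outside $S_0\cup T$.
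\end{proof}

Let $\rho_0=\Ind_M^F\xi$ and let $\ol\rho:G_F\to\GL_2(k)$ be its reduction. It is totally odd, and its image is a $2$-group of exponent dividing $8$. Put
\[ \psi=\omega^{-1}\det\rho_0.\]
This character is totally even and has order prime to $p$. Let $R$ be the set of primes at which it ramifies. Then $S\subset R$, and $\rho_0|_{I_v}\cong1\oplus\psi$ for every $v\nmid p$. In particular, $\rho_0$ is unramified outside $R$.

The character $\chi=\xi/\xi^c$, where $c$ is complex conjugation, has order $4$. The adjoint representation therefore decomposes into two absolutely irreducible pieces,
\begin{equation}\label{addecomp}
W:=\ad^0\ol\rho=W_1\oplus W_2,\qquad W_1=k(\theta),\quad W_2=\Ind_M^F\ol\chi.
\end{equation}
They are orthogonal for the trace form, which we use to identify $W$ with its dual.

The projective image $D$ of $\ol\rho$ is dihedral of order $8$. We call its elements outside the image of $G_M$ \emph{reflections}. The group $D$ is generated by the images of inertia groups at primes not dividing $p$. Hence, if $L$ is the field cut out by $W$ and $\mu_p$, then
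\[ \Gal(L/F)=D\times\Gal(F(\zeta_p)/F).\]
This group has order prime to $p$. It follows also that $\ol\rho$ is absolutely irreducible on $G_{F(\zeta_p)}$ and that $H^0(G_F,W)=H^0(G_F,W(1))=0$.

Call a prime $\mf q\notin R$ \emph{admissible} if $N\mf q\equiv-1\pmod p$ and $\tr\ol\rho(\Frob_{\mf q})=0$. If $v$ divides $p$ or is admissible, then $\ol\rho|_{G_v}$ is a sum of two distinct characters. We single out one of them, $\ol\lambda_v$. It is the trivial one if $v\mid p$, and either one if $v$ is admissible. We get a $G_v$-stable decomposition
\[ W=\mf t\oplus\mf n\oplus\mf n',\]
where $\mf t$ is the diagonal line and $\mf n$ maps the $\ol\lambda_v$-line to the other line.

For a finite set $Q$ of admissible primes, define subspaces of $H^1(G_v,W)$ by
\[
\mc L_v=\begin{cases}
H^1_{\mathrm{ur}}(G_v,\mf t)\oplus H^1(G_v,\mf n)&\text{if }v\mid p,\\
H^1(G_v,\mf n)&\text{if }v\in Q,\\
H^1_{\mathrm{ur}}(G_v,W)&\text{for all other finite }v.
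\end{cases}
\]
Let $\Sel(Q)\subset H^1(G_F,W)$ and $\Sel^*(Q)\subset H^1(G_F,W(1))$ be the Selmer groups given by the $\mc L_v$ and by their annihilators $\mc L_v^\perp$.

For $v\mid p$, the group $G_v$ acts on $\mf n$ by $\xi_w$, which is neither $1$ nor $\ol\eps$. So $\dim\mc L_v-\dim H^0(G_v,W)$ equals $[F_v:\QQ_p]$. This difference is $0$ at the other finite places and $-1$ at each real place. The formula of Greenberg and Wiles \cite[Theorem 2.19]{DDT} gives
\begin{equation}\label{balance}
\dim\Sel(Q)=\dim\Sel^*(Q).
\end{equation}

\begin{proposition}\label{kill}
There is a finite set $Q$ of admissible primes with $\#Q\equiv d\pmod2$ and $\Sel(Q)=\Sel^*(Q)=0$.
\end{proposition}
\begin{proof}
Start with any $Q$ of the right parity. It is enough to show that if $\Sel(Q)\neq0$, then adding two primes can lower its dimension.

We first describe the effect of adding one admissible prime $\mf q$, with Frobenius $\sigma$. It acts by $1$ on $\mf t$ and by $-1$ on $\mf n\oplus\mf n'$, and the signs are reversed on $W(1)$. A character of $G_{\mf q}$ has one-dimensional $H^1$ in both cases. This $H^1$ is unramified if the sign is $1$, and has no non-zero unramified class if the sign is $-1$. Consequently:
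\begin{itemize}
\item an unramified class $x$ for $W$ lies in $H^1(G_{\mf q},\mf n)$ if and only if it is locally trivial, that is, $x(\sigma)\perp\mf t$;
\item an unramified class $y$ for $W(1)$ annihilates $H^1(G_{\mf q},\mf n)$ if and only if $y(\sigma)\perp\mf n$;
\item the restriction to $I_{\mf q}$ of any class for $W(1)$ takes values in $\mf t$.
\end{itemize}
Suppose that some $y\in\Sel^*(Q)$ has $y(\sigma)\not\perp\mf n$. Enlarging the condition at $\mf q$ from $H^1_{\mathrm{ur}}$ to $H^1_{\mathrm{ur}}\oplus H^1(G_{\mf q},\mf n)$ then lowers the dimension of the dual Selmer group by one. By the Greenberg--Wiles formula it leaves the Selmer group unchanged. Therefore
\begin{equation}\label{effect}
\Sel(Q\cup\{\mf q\})=\{x\in\Sel(Q):x(\sigma)\perp\mf t\}.
\end{equation}

Next we determine which $\sigma$ are available. Fix a non-zero $y\in\Sel^*(Q)$. Restriction to $G_L$ is injective on $H^1$, as $p\nmid[L:F]$. So the $k$-span of the values of a class on $G_L$ is the sum of those $W_i$ in which the class has a non-zero component. Let $L_1/L$ be the extension cut out by all of $\Sel(Q)$, and $L_2/L$ the one cut out by $y$. The element $(1,-1)\in\Gal(L/F)$ acts by $1$ on $\Gal(L_1/L)$ and by $-1$ on $\Gal(L_2/L)$, so these extensions are linearly disjoint.

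Let $s\in D$ have order $2$, and lift $(s,-1)$ to an element $\sigma_0$ of order $2$ in $\Gal(L_1L_2/F)$. Cocycles are coboundaries on $\langle\sigma_0\rangle$, so $x(\sigma_0)\perp\mf t$ for all $x\in\Sel(Q)$ and $y(\sigma_0)\perp\mf n$, where $\mf t$ and $\mf n$ are attached to $s$. For any $h\in\Gal(L_1L_2/L)$, the Chebotarev theorem gives an admissible prime with Frobenius $\sigma=h\sigma_0$. The conditions on $x(\sigma)$ and $y(\sigma)$ then become the same conditions on $x(h)$ and $y(h)$, and we can choose the restrictions of $h$ to $L_1$ and $L_2$ independently.

There are two kinds of $s$. If $s$ is a reflection, then $\mf t\subset W_2$, and $\mf t^\perp$ is the orthogonal sum of $W_1$ and a line in $W_2$. Neither of these two lines is isotropic, so the isotropic line $\mf n$ pairs non-trivially with both $W_1$ and $W_2$. If $s$ is central, then $\mf t=W_1$ and $\mf n\subset W_2$.

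For the first prime $\mf q_1$, take $s$ to be a reflection, and take $h$ trivial on $L_1$ with $y(h)\not\perp\mf n$. Put $Q_1=Q\cup\{\mf q_1\}$. By \eqref{effect} we have $\Sel(Q_1)=\Sel(Q)$, so $\dim\Sel^*(Q_1)=\dim\Sel^*(Q)$ by \eqref{balance}. The classes in $\Sel^*(Q_1)$ that are unramified at $\mf q_1$ form a subspace of $\Sel^*(Q)$ not containing $y$. Hence some $y_1\in\Sel^*(Q_1)$ is ramified at $\mf q_1$. Since $\mf t\subset W_2$, the class $y_1$ has a non-zero $W_2$-component.

For the second prime, repeat the construction with $Q_1$ and $y_1$. Choose a non-zero $x\in\Sel(Q_1)$. Take $s$ to be a reflection if $x$ has a non-zero $W_2$-component, and central otherwise. In both cases there is an $h$ with $x(h)\not\perp\mf t$ and $y_1(h)\not\perp\mf n$. By \eqref{effect} the dimension drops.
\end{proof}

Fix such a set $Q$. Choose a prime $\mf r\notin R\cup Q$ that is inert in $M$ and has $N\mf r\equiv1\pmod p$. Then $\ol\rho(\Frob_{\mf r})$ has two eigenvalues $\pm\ol\beta$. Let $\Delta=\langle\delta\rangle$ be a group of order $p$ and put $\Lambda=\OO[\Delta]$. Fix a surjection $\kappa:(\OO_F/\mf r)^\times\to\Delta$, which we also view as a character of $I_{\mf r}$.

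Let $A$ be a complete noetherian local $\Lambda$-algebra with residue field $k$. We call a deformation of $\ol\rho$ to $A$ \emph{good} if it has determinant $\psi\eps$, is unramified outside $R\cup Q\cup\{\mf r\}$, and satisfies the following conditions.
\begin{enumerate}
\item[(i)] At $v\mid p$, it has an unramified quotient $\lambda_v$, free of rank one, lifting $\ol\lambda_v$.
\item[(ii)] At $v\in R$ with $v\nmid p$, its restriction to $I_v$ is $1\oplus\psi$.
\item[(iii)] At $\mf q\in Q$, it is an extension of an unramified lift $\lambda_{\mf q}$ of $\ol\lambda_{\mf q}$ by $\lambda_{\mf q}\eps$.
\item[(iv)] At $\mf r$, it is a sum of two characters, and the one lifting the eigenvalue $\ol\beta$ restricts to $\kappa$ on $I_{\mf r}$.
\end{enumerate}

\begin{proposition}\label{unique}
For every such $A$, there is exactly one good deformation of $\ol\rho$ to $A$. This remains true when $E$ is enlarged.
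\end{proposition}
\begin{proof}
This is the argument of \cite{Ra02} and \cite[\S1]{Ta03}. By induction and passage to the limit, it suffices to show that a good deformation lifts uniquely along a surjection of artinian $\Lambda$-algebras with kernel of length one.

Each local condition admits lifts. For (ii) and (iv) one only has to lift the value of a character on Frobenius. For (i) one lifts $\lambda_v$ and then the extension class, which is possible because $H^2(G_v,\mf n)=0$. For (iii) the character $\lambda_{\mf q}$ is determined by $\lambda_{\mf q}^2=\psi$, and the extension class lifts by Kummer theory. In each case the set of local lifts satisfying the condition is a torsor under the cocycles with class in $\mc L_v$.

Let $G_\Sigma$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma=R\cup Q\cup\{\mf r\}$ and infinity. The obstruction to a global lift with determinant $\psi\eps$ is a locally trivial class in $H^2(G_\Sigma,W)$. The group of such classes is dual to a subgroup of $\Sel^*(Q)=0$, so a lift exists. By Poitou--Tate duality and Proposition \ref{kill}, the map
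\[ H^1(G_\Sigma,W)\longrightarrow\bigoplus_{v\in\Sigma}H^1(G_v,W)/\mc L_v\]
is bijective. So exactly one twist of this lift by a cohomology class is good. The vanishing of the Selmer groups is unaffected by enlarging $k$.
\end{proof}

Let $\rho:G_F\to\GL_2(\Lambda)$ be the good deformation to $\Lambda$. The next proposition is the source of our upper bound. Put $j=1$ if $e=0$ and $j=2$ if $e\geq1$, so that $\delta^j\neq1$.

\begin{proposition}\label{coefficient}
There is an $h\in G_F$ such that the coefficients of $\delta^j$ and $\delta^{-j}$ in $\tr\rho(h^n)\in\OO[\Delta]$ are equal and have valuation exactly $e$.
\end{proposition}
\begin{proof}
Use a basis in which $\rho|_{G_{\mf r}}$ is diagonal. The image of $\rho$ contains $\tau=\diag(\delta,\delta^{-1})$. It also contains the prime-to-$p$ part $s=\diag(\beta,-\beta)$ of $\rho(\Frob_{\mf r})$, where $\beta$ is the Teichm\"uller lift of $\ol\beta$. Let $H$ be a Sylow $2$-subgroup of the image containing $s$. It maps isomorphically onto the image of $\ol\rho$, and the eigenvalues of its elements are the Teichm\"uller lifts of their reductions.

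Let $g\in H$ lie over an element of $\ol\rho(I_{w_0})$ with eigenvalues $1$ and $i=\sqrt{-1}$. The element $sg$ lies over a reflection, so it has trace zero. Hence both diagonal entries of $g$ equal $(1+i)/2$. Write $(1+i)/2=\zeta a$ with $\zeta^2=i$ and $a^2=1/2$, and choose $h$ with $\rho(h)=\tau g$. Then $\rho(h)$ has determinant $\zeta^2$ and trace $\zeta z$, where $z=a(\delta+\delta^{-1})$. Thus
\[ \tr\rho(h^n)=\zeta^nC_n(z),\]
where $C_m\in\ZZ[Y]$ is defined by $C_m(t+t^{-1})=t^m+t^{-m}$. This element is invariant under $\delta\mapsto\delta^{-1}$, and the case $e=0$ is clear.

For $e\geq1$, we show by induction that
\begin{equation}\label{induct}
C_{p^e}(z)=b_e+p^eu_e,
\end{equation}
where $b_e\in\OO$, the element $b_e^2-4$ is a unit, and the coefficient of $\delta^{-2}$ in $u_e\in\Lambda$ is a unit.

The polynomial $C_p(Y)=Y^p-pY^{p-2}+\cdots$ is odd and is congruent to $Y^p$ modulo $p$. So in $\OO[X^{\pm1}]$ we have
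\[ C_p\bigl(a(X+X^{-1})\bigr)=a^p(X^p+X^{-p})+p\,u(X),\]
where $u$ involves only the odd exponents from $2-p$ to $p-2$. These are distinct modulo $p$. The coefficient of $X^{p-2}$ in $u$ is the unit $a^p-a^{p-2}=-a^{p-2}/2$. This gives \eqref{induct} for $e=1$, with $u_1=u(\delta)$ and $b_1=2a^p$, since $b_1^2-4\equiv-2$.

For the inductive step, expand $C_{p^{e+1}}(z)=C_p(b_e+p^eu_e)$ by Taylor's formula. The terms of degrees $2,\dots,p-1$ are divisible by $p^{2e+1}$ and the term of degree $p$ by $p^{pe}$. Hence
\[ C_{p^{e+1}}(z)\equiv C_p(b_e)+p^eC_p'(b_e)u_e\pmod{p^{e+2}\Lambda}.\]
From $C_p'(t+t^{-1})=p(t^p-t^{-p})/(t-t^{-1})$ we get $p^{-1}C_p'(Y)\equiv(Y^2-4)^{(p-1)/2}\pmod p$. So $C_p'(b_e)$ is $p$ times a unit. We take $b_{e+1}=C_p(b_e)\equiv b_e^p$, which completes the induction.
\end{proof}

\section{The spectral side}

Since $\#Q\equiv d\pmod 2$, there is a quaternion algebra $B/F$ ramified exactly at $Q$ and at all real places. Let $\Af$ be the finite adeles of $F$ and put $B_f=B\otimes_F\Af$. Define a compact open subgroup $\mc U=\prod\mc U_v$ of $B_f^\times$ as follows. For $v\in R$, take $\mc U_v=\mc U_1(v^c)$, where $v^c$ is the conductor of $\psi$ at $v$. At $\mf r$, take the matrices in $\GL_2(\OO_{F,\mf r})$ that are upper triangular modulo $\mf r$ with ratio of diagonal entries in $\ker\kappa$. Elsewhere take the units of a maximal order.

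Let $\mc S$ be the finite-dimensional space of $E$-valued functions on $B^\times\backslash B_f^\times/\mc U$ on which $\Af^\times$ acts by $\psi$. No one-dimensional automorphic representation contributes to it, because $\psi$ is ramified at the primes $v\in R$ while $\det\mc U_v=\OO_{F,v}^\times$. By the Jacquet--Langlands correspondence and multiplicity one \cite{JL70}, after enlarging $E$,
\[ \mc S=\bigoplus_\pi\mc S_\pi.\]
Here $\pi$ runs over the cuspidal representations of parallel weight $2$ and central character $\psi$ that are unramified twists of Steinberg at $Q$ and have $\mc U_v$-fixed vectors at all other $v$. The summand $\mc S_\pi$ is the space of $\mc U$-fixed vectors in the transfer of $\pi$ to $B^\times$.

The following commuting Hecke operators will be called \emph{basic}.
\begin{itemize}
\item For $\mf l\notin R\cup Q\cup\{\mf r\}$, the operator $P_{\mf l}\in\ZZ[T_{\mf l},S_{\mf l}]$ obtained by expressing $X^n+Y^n$ in terms of $X+Y=T_{\mf l}$ and $XY=N\mf l\cdot S_{\mf l}$.
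\item For $v\in R$, the operator $U_v^n$.
\item For $\mf q\in Q$, right translation $\Pi_{\mf q}$ by a uniformizer of $B_{\mf q}$.
\end{itemize}
A basic operator $X$ acts on $\mc S_\pi$ by a scalar $X(\pi)$. This scalar lies in $\OO$, since $X$ preserves the $\OO$-valued functions. We have
\begin{equation}\label{Pl}
P_{\mf l}(\pi)=\tr\rho_\pi(\Frob_{\mf l}^n)\equiv\bigl(\tr\rho_\pi(\Frob_{\mf l})\bigr)^n,
\end{equation}
and $\Pi_{\mf q}(\pi)=\lambda(\Frob_{\mf q})$ with $\lambda$ as in (L3). We also let $\langle\delta^j\rangle$ be right translation by $\diag(t,1)\in\GL_2(\OO_{F,\mf r})$, where $\kappa(t)=\delta^j$.

\begin{proposition}\label{isolate}
For each character $\nu:\Delta\to\OO^\times$, there is a representation $\pi_\nu$ occurring in $\mc S$ with $\rho_{\pi_\nu}\cong\nu\circ\rho$. These $p$ representations are distinct, and $\langle\delta^j\rangle$ has trace $\nu(\delta^j)+\nu(\delta^{-j})$ on $\mc S_{\pi_\nu}$. A representation $\pi$ occurring in $\mc S$ is one of the $\pi_\nu$ if and only if $X(\pi)\equiv X(\pi_1)$ for every basic operator $X$.
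\end{proposition}
\begin{proof}
We apply Theorem \ref{kisin} to $\nu\circ\rho$. At $v\mid p$, it is an extension of $\lambda_v$ by $\psi\lambda_v^{-1}\eps$. Such an extension is potentially semistable and potentially ordinary, with Hodge--Tate weights $0$ and $1$. Since $\psi\lambda_v^{-2}\neq1$, it is potentially crystalline, and hence potentially Barsotti--Tate \cite{Br00}.

To find $\pi'$, take an algebraic Hecke character of $M$ whose infinity type is the CM type formed by the $p$-adic embeddings inducing the chosen primes $w\mid p$. After a twist by a character of finite order, its $p$-adic character is congruent to $\xi$. Its automorphic induction $\pi'$ has the required properties.

So $\nu\circ\rho\cong\rho_{\pi_\nu}$ for some $\pi_\nu$. Conditions (i)--(iii) and (L1)--(L3) show that $\pi_\nu$ has the required local components at $R\cup Q$. They also show, with \eqref{Pl}, that $X(\pi_\nu)\equiv X(\pi_1)$ for every basic $X$. By (iv), the component at $\mf r$ is a principal series whose characters restrict to $(\nu\kappa)^{\pm1}$ on the units. Its space of $\mc U_{\mf r}$-fixed vectors has dimension two, and $\langle\delta^j\rangle$ acts on it with eigenvalues $\nu(\delta^{\pm j})$. The other local spaces of fixed vectors are lines. Condition (iv) recovers $\nu$ from $\nu\circ\rho$, so the $\pi_\nu$ are distinct.

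Conversely, suppose that $\pi$ satisfies the congruences. The $n$th power map is injective on $k$, so \eqref{Pl} gives $\ol\rho_\pi\cong\ol\rho$. By (L1)--(L3) and the congruences for $U_v^n$ and $\Pi_{\mf q}$, the representation $\rho_\pi$ satisfies (i)--(iii). Since $\pi_{\mf r}$ has a $\mc U_{\mf r}$-fixed vector, it is either an unramified twist of Steinberg or a principal series whose characters factor through $\kappa$ on the units. The first case is excluded because the eigenvalues of $\ol\rho(\Frob_{\mf r})$ have ratio $-1$, while $N\mf r\equiv1$. So (iv) holds when $\OO$ is made a $\Lambda$-algebra through some $\nu$. Proposition \ref{unique} gives $\rho_\pi\cong\nu\circ\rho$, and therefore $\pi=\pi_\nu$.
\end{proof}

\begin{proposition}\label{operator}
Let $\mc K$ be a finite set of quadratic extensions of $F$, not containing $M$. There is a finite product
\begin{equation}\label{Phi}
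\Phi=\langle\delta^j\rangle\prod_{\mf l}P_{\mf l}^{m_{\mf l}}\prod_{v\in R}U_v^{nm_v}\prod_{\mf q\in Q}\Pi_{\mf q}^{m_{\mf q}},
\end{equation}
with non-negative exponents, such that
\begin{enumerate}
\item[(a)] $m_v\geq1$ for every $v\in S$;
\item[(b)] for every $K'\in\mc K$, the exponent $m_{\mf l}$ is odd for some $\mf l$ inert in $K'$;
\item[(c)] $\ord_p\tr(\Phi\mid\mc S)\leq e+1$.
\end{enumerate}
\end{proposition}
\begin{proof}
For each $\pi$ in $\mc S$ other than the $\pi_\nu$, choose a basic operator $X_\pi$ with $X_\pi(\pi)\not\equiv X_\pi(\pi_1)$.

For $K'\in\mc K$, choose $\sigma\in G_M\setminus G_{K'}$, and choose $\iota\in I_{w_0}$ with $\chi(\iota)$ of order $4$. Both $\sigma$ and $\sigma\iota^2$ lie in $G_M\setminus G_{K'}$. On at least one of them $\chi\neq-1$, so that $\tr\ol\rho\neq0$. Hence there are infinitely many primes $\mf l_{K'}$ inert in $K'$ for which $P_{\mf l_{K'}}(\pi_1)$ is a unit. We choose these primes distinct from each other and from the primes of the operators $X_\pi$. The eigenvalues $U_v^n(\pi_1)$ are units by (L1) and (L2). Put
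\[
Y=\prod_\pi\frac{X_\pi-X_\pi(\pi)}{X_\pi(\pi_1)-X_\pi(\pi)}\cdot\prod_{v\in S}\frac{U_v^n}{U_v^n(\pi_1)}\cdot\prod_{K'\in\mc K}\frac{P_{\mf l_{K'}}}{P_{\mf l_{K'}}(\pi_1)}.
\]
This is a polynomial over $\OO$ in the basic operators. It acts on each $\mc S_{\pi_\nu}$ by a scalar congruent to $1$, and it kills the other summands. Choose $m$ so large that $Y(\pi_\nu)^{p^m}\equiv1\pmod{p^{e+2}}$ for all $\nu$.

By Proposition \ref{coefficient} and the Chebotarev theorem, there is a further prime $\mf l$ with
\[ \tr\rho(\Frob_{\mf l}^n)\equiv\tr\rho(h^n)\pmod{p^{e+1}\Lambda}.\]
Write the left side as $\sum_{r\bmod p}c_r\delta^r$. Then $\ord_p(c_j+c_{-j})=e$. By Proposition \ref{isolate}, modulo $p^{e+2}$ we have
\[
\tr\bigl(\langle\delta^j\rangle P_{\mf l}Y^{p^m}\mid\mc S\bigr)\equiv\sum_\nu\bigl(\nu(\delta^j)+\nu(\delta^{-j})\bigr)\sum_rc_r\nu(\delta^r)=p(c_j+c_{-j}).
\]
So this trace has valuation $e+1$. The operator $\langle\delta^j\rangle P_{\mf l}Y^{p^m}$ is an $\OO$-linear combination of products \eqref{Phi}. Each of them satisfies (a), and also (b), since $P_{\mf l_{K'}}$ occurs with exponent exactly $p^m$. At least one of them must satisfy (c).
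\end{proof}

\section{The geometric side}

We now compute the trace of an operator $\Phi$ as in Proposition \ref{operator} in terms of class numbers. The operator is given by a compactly supported, bi-$\mc U$-invariant, $\ZZ$-valued function $\phi=\prod\phi_v$ on $B_f^\times$. Put
\[ f(g)=\sum_{z\in\Af^\times/(\Af^\times\cap\,\mc U)}\psi(z)\phi(zg).\]
The sum is finite, and $f=\prod f_v$ with each $f_v$ taking values in $\OO$.

Let $G$ be the algebraic group $B^\times/F^\times$, and give the image $\ol{\mc U}_v$ of $\mc U_v$ in $G(F_v)$ volume $1$. Since $B$ is totally definite, $G(F)$ is discrete and cocompact in $G(\Af)$. Integrating the kernel of $\Phi$ over the diagonal gives
\begin{equation}\label{trace}
\tr(\Phi\mid\mc S)=\sum_\gamma J(\gamma),\qquad J(\gamma)=\int_{G(F)_\gamma\backslash G(\Af)}f(x^{-1}\gamma x)\,dx.
\end{equation}
Here $\gamma\in B^\times$ runs over representatives for the conjugacy classes of $G(F)$, and $G(F)_\gamma$ is the centralizer. Only finitely many terms are non-zero. All the integrals are finite sums with rational weights, so they make sense in $E$.

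\begin{proposition}\label{terms}
Suppose that $J(\gamma)\neq0$. Then $K=F(\gamma)$ is a CM quadratic extension of $F$, and the following hold for $u=\gamma/\ol\gamma$.
\begin{enumerate}
\item[(a)] The element $u$ is not a $p$th power in $K$, and all its valuations are divisible by $n$.
\item[(b)] The primes of $S$ split in $K$, and $K\notin\mc K\cup\{M\}$.
\item[(c)] If $\zeta_p\notin K$, then $\ord_pJ(\gamma)\geq1+\ord_p\#A_K^-$.
\end{enumerate}
\end{proposition}
\begin{proof}
At $\mf r$, a scalar multiple of $\gamma$ is conjugate to an element of $\diag(t,1)\mc U_{\mf r}$. By Hensel's lemma, $\gamma$ has two distinct eigenvalues in $F_{\mf r}$, whose ratio is a unit with image $\delta^{\pm j}\neq1$ under $\kappa$. So $\gamma$ is not central, and $K$ is a CM field because $B$ is totally definite. Moreover, $\mf r$ splits in $K$, whence $K\neq M$, and $u$ is not a $p$th power.

In particular $u\neq-1$. The centralizer of $\gamma$ in $G$ is therefore the torus $T=K^\times/F^\times$. Give the maximal compact subgroup $T_v^0$ of $T(F_v)$ volume $1$. Then
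\[ J(\gamma)=\vol\bigl(T(F)\backslash T(\Af)\bigr)\prod_vO_v,\]
where the orbital integral $O_v$ is
\begin{equation}\label{orbital}
O_v=\sum_{x\in T(F_v)\backslash G(F_v)/\ol{\mc U}_v}\bigl[T_v^0:T(F_v)\cap x\ol{\mc U}_vx^{-1}\bigr]\,f_v(x^{-1}\gamma x)\in\OO.
\end{equation}
By assumption, no $O_v$ vanishes.

We finish the proof of (a). If $v$ does not split in $K$, then $u$ is a unit above $v$. This covers the primes of $Q$, and we have seen that $u$ is a unit above $\mf r$. Let $\mf l\notin R\cup Q\cup\{\mf r\}$ be split. The orbital integral of a spherical function at a regular diagonal matrix with valuations $(a,b)$ is a multiple of the coefficient of $X^aY^b$ in its Satake transform (\cite[\S4.2]{Car79}). The transform of $\phi_{\mf l}$ is a constant times $(X^n+Y^n)^{m_{\mf l}}$. So $O_{\mf l}\neq0$ forces $n\mid a-b$, and $\pm(a-b)$ are the valuations of $u$ above $\mf l$.

For $v\in R$, the function $\phi_v$ is supported on $\mc U_v\diag(\varpi_v^{nm_v},1)\mc U_v$, where $\varpi_v$ is a uniformizer. If $m_v=0$, then $u$ is a unit above $v$. If $m_v\geq1$, every matrix in this double coset is integral with unit trace, and its determinant has valuation $nm_v$. So its eigenvalues lie in $F_v$ and have valuations $0$ and $nm_v$. This proves (a), and it shows that the primes of $S$ split in $K$.

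If $m_{\mf l}$ is odd, then the reduced norm of $\gamma$ has valuation congruent to $nm_{\mf l}$ modulo $2$ at $\mf l$. This valuation is odd, so $\mf l$ is not inert in $K$. Hence $K\notin\mc K$, which proves (b).

For (c), identify $T$ with the torus of elements of norm one by $x\mapsto x/\ol x$. Then $T(F)\cap\prod T_v^0$ is the group of roots of unity of $K$, whose order is prime to $p$. The group $T(F)\backslash T(\Af)/\prod T_v^0$ is the quotient of the class group of $K$ by the classes of the ideals fixed by complex conjugation. Its $p$-part is $A_K^-$. Thus
\[ \ord_p\vol\bigl(T(F)\backslash T(\Af)\bigr)=\ord_p\#A_K^-.\]
Finally, the ratio of eigenvalues identifies $T^0_{\mf r}$ with $\OO_{F,\mf r}^\times$. It maps $T(F_{\mf r})\cap x\ol{\mc U}_{\mf r}x^{-1}$ into the kernel of $\kappa$. So every index in \eqref{orbital} is divisible by $p$ when $v=\mf r$, and $O_{\mf r}\in p\OO$.
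\end{proof}

Comparing the two sides gives our main result.

\begin{theorem}\label{main}
Let $F$ be a totally real field, $p$ an odd prime, $e\geq0$ an integer, and $S$ a finite set of primes of $F$. There are infinitely many CM quadratic extensions $K/F$ in which every prime of $S$ splits and for which
\[ A_K^-\cong\ZZ/p^e\ZZ.\]
\end{theorem}

\begin{remark}\mbox{}
\begin{enumerate}
\item[(i)] This is Conjecture \ref{conj} for cyclic groups. In particular, over any $F$, every non-negative integer is the $p$-adic valuation of infinitely many relative class numbers $h_K/h_F$.
\item[(ii)] If $p\nmid h_F$, then the whole $p$-class group of $K$ is cyclic of order $p^e$.
\item[(iii)] The identity term of the trace formula, which involves $\zeta_F(-1)$, does not occur in \eqref{trace}. Nothing is assumed about the class number of $M$ either, since Proposition \ref{kill} applies whatever the initial Selmer group is. This is why no odd prime has to be excluded.
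\end{enumerate}
\end{remark}

\begin{proof}
Enlarge $S$ and make the choices of \S\ref{sec:def}. Let $\mc K$ be any finite set of quadratic extensions of $F$ other than $M$. If $F(\zeta_p)/F$ is quadratic, add it to $\mc K$. This is allowed because $M/F$ is ramified at a prime not dividing $p$.

Take $\Phi$ as in Proposition \ref{operator}. By \eqref{trace}, some $\gamma$ has $\ord_pJ(\gamma)\leq e+1$. Put $K=F(\gamma)$. By Proposition \ref{terms}(b), the primes of $S$ split in $K$ and $K\notin\mc K\cup\{M\}$. In particular, $\zeta_p\notin K$. Part (c) gives $\#A_K^-\leq p^e$. Part (a) and Lemma \ref{nagell} give an element of order $p^e$ in $A_K^-$. So $A_K^-\cong\ZZ/p^e\ZZ$. Since $\mc K$ was arbitrary, there are infinitely many such $K$.
\end{proof}

\appendix
\section{Degrees of coefficient fields}

Maeda's conjecture implies that every positive integer is the degree of the field $\QQ(f)$ generated by the Fourier coefficients of some newform $f$. Powers of Hecke characters allow us to prove this for odd prime powers. The facts on CM newforms that we use are in \cite[\S3]{Ri77}.

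\begin{theorem}\label{app}
Let $n=p^e$ with $p$ odd and $e\geq1$. There are infinitely many newforms $f$, with complex multiplication by distinct fields, such that $[\QQ(f):\QQ]=n$.
\end{theorem}
\begin{proof}
By Theorem \ref{main} there are infinitely many imaginary quadratic fields $K\subset\CC$ with class group $C\times C'$, where $C$ is cyclic of order $n$ and $h'=\#C'$ is prime to $p$. Their only units are $\pm1$. Put $m=2h'$.

If the class of $\mf a$ lies in $C'$, write $\mf a^{h'}=(\alpha)$ and put $\eta(\mf a)=\alpha^2$. Choose an ideal $\mf b$ whose class generates $C$, and write $\mf b^n=(\beta)$. Extend $\eta$ to all ideals by letting $\eta(\mf b)$ be an $n$th root of $\beta^m$. Then $\eta$ is a Hecke character of conductor $1$ and type $(m,0)$. Since $\mf b^{n/p}$ is not principal and $p\nmid m$, the element $\beta^m$ is not a $p$th power in $K$. So $X^n-\beta^m$ is irreducible over $K$, and the field $K(\eta)$ of values of $\eta$ has degree $n$ over $K$.

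The series $f=\sum_{\mf a}\eta(\mf a)q^{N\mf a}$ is a newform of weight $m+1$. Its coefficients are real, because $\eta(\mf a)\eta(\ol{\mf a})=N\mf a^m=|\eta(\mf a)|^2$. The form $f$ determines $\eta$ among the Hecke characters of $K$ of type $(m,0)$. So an automorphism of $\CC$ over $K$ fixes $f$ if and only if it fixes $\eta$, and $K\cdot\QQ(f)=K(\eta)$. As $\QQ(f)$ is real, its degree over $\QQ$ is $[K(\eta):K]=n$.
\end{proof}

\end{document}
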